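\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=1.08in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem,booktabs,placeins}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\hh}{\mathsf{h}}

\title[Displaceability of generalized Polterovich Lagrangians]
{Displaceability of all generalized Polterovich Lagrangians in
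$\mathbb{C}P^n(\sqrt2)$ and $Q^n(\sqrt2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which generalized Polterovich Lagrangians are displaceable, in
every dimension and for every size $0<r<1$. For $0\le k\le m$ and
$n=k+m+1\ge2$, the Lagrangian $L^P_{k,m,r}\subset\CP^n(\sqrt2)$ is
displaceable if and only if $r>\frac{k+1}{n+1}$, and
$L^Q_{k,m,r}\subset Q^n(\sqrt2)$ is displaceable if and only if
$r>\frac{k+1}{k+2}$. This settles all the monotone cases that remained open
in quadrics. For $n=2$ it proves the conjecture of Tonkonog and Vianna on a
continuum of nondisplaceable tori in $\CP^2$. The displacements are built from
probes and permutations of coordinates. The obstruction comes from spectral
invariants with integer coefficients.
\end{abstract}

\maketitle

\section{Introduction}

One of the first questions to ask about a Lagrangian submanifold is whether a
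Hamiltonian flow can move it off itself. Generalizing a torus in $T^*S^2$ that
goes back to Polterovich \cite{Pol91} and was studied by Albers and
Frauenfelder \cite{AF08}, Oakley and Usher \cite{OU16} constructed the
\emph{generalized Polterovich Lagrangians}
\[
L^P_{k,m,r}\subset\CP^n(\sqrt2),\qquad L^Q_{k,m,r}\subset Q^n(\sqrt2).
\]
Throughout, $0\le k\le m$, $m\ge1$, $n=k+m+1$ and $0<r<1$. For each $(k,m)$
one value of $r$ gives a monotone Lagrangian, written $L^P_{k,m}$ or
$L^Q_{k,m}$.

We call a compact subset $K$ of a symplectic manifold \emph{displaceable} if
\[
\phi(K)\cap K=\varnothing
\]
for some Hamiltonian diffeomorphism $\phi$. Oakley and Usher displaced many of
the monotone members, and asked about $L^P_{0,2}$ and about $L^Q_{k,m}$ for
$k\ge1$. Brendel and Piccirilli \cite{BP26b} showed that $L^Q_{1,1}$ is
nondisplaceable, and Lou and Zhang \cite{LZ26} displaced $L^P_{0,2}$. This left
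the infinite family $L^Q_{k,m}$ with $k\ge1$ and $k+m\ge3$. Tables
\ref{tab:P} and \ref{tab:Q} compare these results with ours.

\begin{table}[htbp]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{@{}llclc@{}}
\toprule
$(k,m)$ & Ambient manifold & $L^P_{k,m}$ & Reference & $L^P_{k,m,r}$ is ND iff\\
\midrule
$(0,1)$ & $\CP^2$ & ND & \cite{ChS10,OU16} & $r\le1/3$\\
$(1,1)$ & $\CP^3$ & ND & \cite{OU16} & $r\le1/2$\\
$(0,2)$ & $\CP^3$ & D & \cite{LZ26} & $r\le1/4$\\
$k+m\ge3$ & $\CP^n$ & D & \cite{OU16} & $r\le(k+1)/(n+1)$\\
\bottomrule
\end{tabular}
\caption{Projective spaces (D: displaceable, ND: nondisplaceable). The
references concern the monotone member. The last column is
Theorem~\ref{thm:P}.}
\label{tab:P}
\end{table}

\begin{table}[htbp]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{@{}llclc@{}}
\toprule
$(k,m)$ & Ambient manifold & $L^Q_{k,m}$ & Reference & $L^Q_{k,m,r}$ is ND iff\\
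\midrule
$(0,1)$ & $Q^2$ & ND & \cite{ChS10,OU16} & $r\le1/2$\\
$(0,m)$, $m\ge2$ & $Q^{m+1}$ & D & \cite{OU16} & $r\le1/2$\\
$(1,1)$ & $Q^3$ & ND & \cite{BP26b} & $r\le2/3$\\
$k\ge1$, $k+m\ge3$ & $Q^n$ & \textbf{D} & Corollary~\ref{cor:mon} & $r\le(k+1)/(k+2)$\\
\bottomrule
\end{tabular}
\caption{Quadrics. The last column is Theorem~\ref{thm:Q}. Its first entry was
known; see \cite{FOOO12}.}
\label{tab:Q}
\end{table}
\FloatBarrier

Our two theorems decide the question for all values of the three parameters.

\begin{theorem}\label{thm:P}
The Lagrangian $L^P_{k,m,r}\subset\CP^n(\sqrt2)$ is displaceable if and only if
\[
r>\frac{k+1}{n+1}.
\]
\end{theorem}

\begin{theorem}\label{thm:Q}
The Lagrangian $L^Q_{k,m,r}\subset Q^n(\sqrt2)$ is displaceable if and only if
\[
r>\frac{k+1}{k+2}.
\]
\end{theorem}

The monotone size is
\begin{equation}\label{eq:rstar}
r_*=\frac{n-1}{n+1}\ \text{ in }\CP^n,\qquad r_*=\frac{n-1}{n}\ \text{ in }Q^n.
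\end{equation}
In both cases it equals the threshold when $m=1$ and exceeds it when $m\ge2$.
This completes the monotone classification.

\begin{corollary}\label{cor:mon}
Each of the monotone Lagrangians $L^P_{k,m}$ and $L^Q_{k,m}$ is displaceable if
and only if $m\ge2$.
\end{corollary}

Much less was known for sizes below $r_*$. Fukaya, Oh, Ohta and Ono
\cite{FOOO12} used bulk deformations to show that the tori
$L^Q_{0,1,r}\subset S^2\times S^2$ are nondisplaceable for $r\le1/2$. Tonkonog
and Vianna \cite{TV18} studied their counterparts $L^P_{0,1,r}\subset\CP^2$,
which they denote by $T_a$ with $a=r$. They noted that these tori are
displaceable for $r>1/3$, and showed that for $r\le1/9$ they cannot be
displaced from the Clifford torus. They conjectured nondisplaceability for all
$r\le1/3$ \cite[Conjecture~1.1]{TV18}. We know of no earlier proof of this
conjecture, which is contained in Theorem~\ref{thm:P}.

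\begin{corollary}
The pairwise disjoint tori $L^P_{0,1,r}\subset\CP^2$, $0<r\le1/3$, are all
nondisplaceable. The same holds for the three-tori $L^P_{1,1,r}\subset\CP^3$,
$0<r\le1/2$, and $L^Q_{1,1,r}\subset Q^3$, $0<r\le2/3$.
\end{corollary}

By \cite[Theorem~B]{BP26a}, every Chekanov--Oakley--Usher Lagrangian in $\CP^n$,
and every one in $Q^n$ with $k=0$, is Hamiltonian isotopic to a generalized
Polterovich Lagrangian. So our theorems classify these as well. We do not treat
the Chekanov--Oakley--Usher Lagrangians in quadrics with $k\ge1$, whose
monotone members are settled in \cite{BP26a,BP26b,LZ26}.

\subsection{Generalized Polterovich submanifolds}

Let $U$ be a Euclidean space. On $U_\C=U\otimes\C$ we write $z\cdot z'$ for the
complex bilinear form and $|z|$ for the Hermitian norm. We use the symplectic
form $d\lambda$ with $\lambda=\operatorname{Im}(\bar z\cdot dz)$, so that
$|z|^2$ generates the scalar circle action, with period $2\pi$. Points of
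projective space are represented by \emph{unit} vectors. A projective line then
has area $2\pi$, which is the normalization denoted by $\CP^n(\sqrt2)$ in
\cite{OU16}. We omit the $\sqrt2$ from now on.

Put $V=\R^{k+1}$ and $W=\R^{m+1}$. Then
\[
\CP^n=\mathbb P\big((V\oplus W)_\C\big),\qquad
Q^n=\{z\cdot z=0\}\subset\mathbb P\big((\R\oplus V\oplus W)_\C\big).
\]
For a real subspace $U$, let $z_U$ be the component of $z$ in $U_\C$. Up to a
constant factor, the moment map of $\SO(U)$ is $\mu_U(z)=z_U\wedge\bar z_U$.
Its norm is
\[
\Lambda_U(z)=\sqrt{|z_U|^4-|z_U\cdot z_U|^2}.
\]
The function $\Lambda_U^2$ is smooth, and it vanishes exactly when $z_U$ is a
complex multiple of a real vector. If $U'\subset U$ then
$\Lambda_{U'}\le\Lambda_U$. If $U'$ is contained in $U$ or orthogonal to it,
then $\Lambda_U^2$ is $\SO(U')$-invariant and hence Poisson commutes with
$\Lambda_{U'}^2$. We abbreviate $\Lambda=\Lambda_{V\oplus W}$.

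\begin{definition}[\cite{OU16}]
The \textbf{generalized Polterovich Lagrangians} $L^P_{k,m,r}$ and
$L^Q_{k,m,r}$ are the subsets
\[
\{\Lambda=r,\ \Lambda_V=0,\ \Lambda_W=0\}
\]
of $\CP^n$ and $Q^n$, respectively.
\end{definition}

To compare with \cite{OU16,LZ26}, identify $\{\Lambda<1\}$ equivariantly with
the open unit disk bundle of $T^*\RP^n$ or $T^*S^n$. Then $\Lambda$ becomes the
length of the covector, and the set above is the part of the zero level of the
moment map of $\SO(k+1)\times\SO(m+1)$ where this length is $r$. The zero
section $S=\{\Lambda=0\}$ is $\RP^n$ or $S^n$. The divisor $D=\{\Lambda=1\}$ is
a quadric $Q^{n-1}$.

\subsection{Displacements and obstructions}

In $\CP^n$ we follow the two-step scheme of Lou and Zhang \cite{LZ26}. We first
move a curve in the reduced surface, as in \cite{OU16,BP26a}, and then apply a
unitary map. Their unitary map of $\CP^3$ works for $r>1/3$. We use instead a
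cyclic permutation of suitable coordinates, which reaches the optimal threshold
in every dimension.

In $Q^n$ we use $k+2$ functions of Gelfand--Zeitlin type (compare \cite{Kim23})
whose sum on the Lagrangian is $1$. We compose several moves modelled on
McDuff's probes \cite{McD11}, each affecting two of these functions. At a point
where the Lagrangian meets its image, none of the functions can be much larger
than $1-r$. This is impossible when $(k+2)(1-r)<1$.

The proof of nondisplaceability uses the spectral invariants over $\Z$ studied
by Kawamoto and Shelukhin \cite{KS23}. We define a class of \emph{negligible}
sets, and show that the hypersurface $\{\Lambda=r\}$ is not negligible for
$0<r<r_*$. The closest earlier result is due to Jo and Kang \cite{JK26}. They
compute the relative symplectic cohomology over $\Z$ of circle bundles in Biran
decompositions \cite{Bir01}, and deduce, for a broad class of divisors, that
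the circle bundles of supercritical radius are heavy. Our hypersurfaces are
circle bundles of this kind, and we do not claim their rigidity as a new
phenomenon. We give a short direct proof of the statement we need: a negligible
hypersurface would split the unit of quantum homology into two integral
idempotents. The splitting adapts the Mayer--Vietoris argument of Varolgunes
\cite{Var21}.

It remains to pass from the hypersurface to the Lagrangian. Here we use the
stem argument of Entov and Polterovich \cite{EP06}. Below the threshold, every
other fibre of $(\Lambda_V,\Lambda_W)$ on the hypersurface turns out to be
negligible, by permutations of the kind used in symmetric probes \cite{Bre23}.
So the Lagrangian cannot be negligible.

\medskip
\noindent\textbf{AI Disclosure.} This paper was written by an AI model.

\section{Proof of main theorems}

\subsection{Displacement in projective spaces}

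On the complexification of a Euclidean plane we use the unitary coordinates
$p_\pm=(z_1\mp iz_2)/\sqrt2$, for which $z_1^2+z_2^2=2p_+p_-$. A complex
multiple of a real vector has $|p_+|=|p_-|$. Let
$Z=\{\Lambda_V=\Lambda_W=0\}\subset\CP^n$ and $u_0=(k+1)/(n+1)$.

\begin{lemma}\label{lem:shift}
A unitary map displaces $Z_+=Z\cap\{|z_V|^2>u_0\}$ from itself.
\end{lemma}

\begin{proof}
Split each of $V$ and $W$ orthogonally into planes and at most one line. Take
the pair of coordinates $p_\pm$ on each plane and one unpaired coordinate on
each line. Number these coordinates $y_1,\dots,y_{n+1}$ so that the pairs are
$(y_1,y_2),(y_3,y_4),\dots$ and the unpaired coordinates come last. If there
are two unpaired coordinates, let $y_n$ belong to $W$ and $y_{n+1}$ to $V$. On
$Z$, paired coordinates have equal moduli.

Let $\sigma(y_1,\dots,y_{n+1})=(y_2,\dots,y_{n+1},y_1)$, and suppose that
$z$ and $\sigma z$ both lie in $Z_+$. The first condition gives $|y_1|=|y_2|$,
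$|y_3|=|y_4|$, and so on. The second gives $|y_2|=|y_3|$, $|y_4|=|y_5|$, and
so on.

If at most one coordinate is unpaired, all $n+1$ moduli agree. Then
$|z_V|^2=u_0$, a contradiction. If two are unpaired, then
$|y_1|^2=\dots=|y_n|^2=:x$. The coordinate $y_{n+1}$ belongs to the $V$-part of
$z$ and to the $W$-part of $\sigma z$. Hence $(k+1)x=|(\sigma z)_V|^2>u_0$, that
is, $x>1/(n+1)$. It follows that $|z_W|^2=(m+1)x>1-u_0$, which contradicts
$|z_V|^2>u_0$.
\end{proof}

\begin{proposition}\label{prop:dispP}
If $r>u_0$, then $L^P_{k,m,r}$ is displaceable.
\end{proposition}

\begin{proof}
On $\Omega=\{z_V\cdot z_V\ne0,\ z_W\cdot z_W\neq0\}$ define
\[
u=|z_V|^2\in(0,1),\qquad
\varphi=\frac12\arg\frac{z_V\cdot z_V}{z_W\cdot z_W}\in\R/\pi\Z .
\]
Both functions are $\SO(V)\times\SO(W)$-invariant. The flow of $u$ rotates
$z_V$, so $\{u,\varphi\}=\pm1$. On $Z$ we have $|z_V\cdot z_V|=|z_V|^2$ and
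$|z_W\cdot z_W|=|z_W|^2$. Thus $\Lambda=0$ on $Z\setminus\Omega$, and on
$Z\cap\Omega$
\[
\Lambda^2=1-|ue^{2i\varphi}+1-u|^2=4u(1-u)\sin^2\varphi .
\]
So $L=L^P_{k,m,r}$ is the preimage in $Z\cap\Omega$ of the closed curve
\[
\Gamma=\{2\sqrt{u(1-u)}\sin\varphi=r\}\subset(0,1)\times(0,\pi).
\]
The map to the unit sphere with height $1-2u$ and longitude $\varphi$ doubles
areas, and it sends $\Gamma$ to the boundary of a cap of height $1-r$. Hence
$\Gamma$ encloses area $\pi(1-r)<\pi(1-u_0)$. There is therefore a compactly
supported Hamiltonian $h_t$ on the rectangle whose time-one map sends $\Gamma$
into $(u_0,1)\times(0,\pi)$.

Let $\rho$ be a cutoff function equal to $1$ near $0$. Since
$|z_V\cdot z_V|^2=u^2-\Lambda_V^2$ and $|z_W\cdot z_W|^2=(1-u)^2-\Lambda_W^2$,
the Hamiltonian $\rho(\Lambda_V^2+\Lambda_W^2)\,h_t(u,\varphi)$ is compactly
supported in $\Omega$ if the support of $\rho$ is small enough. It is
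invariant, so its flow preserves $Z$, and on $Z\cap\Omega$ this flow covers
that of $h_t$. Its time-one map $\psi$ thus satisfies $\psi(L)\subset Z_+$.
Unitary maps are Hamiltonian, so by Lemma~\ref{lem:shift} the Hamiltonian
diffeomorphism $\psi^{-1}\sigma\psi$ displaces $L$.
\end{proof}

\subsection{Coordinates where the moment map is nonzero}

For $\dim U\ge2$, let
\[
C(U)=\{\xi\in U_\C\setminus\{0\}:\xi\cdot\xi=0\}.
\]
This is a complex, hence symplectic, submanifold, and $\Lambda_U=|\xi|^2$ on
it. The quadric $Q^n$ is the reduction of $C(\R^{n+2})$ at $|z|^2=1$. Part (c)
of the next lemma is a version of the disk bundle model of \cite{Bir01,OU16}.

\begin{lemma}\label{lem:charts}
There are diffeomorphisms onto the subsets $\{\Lambda_U>0\}$ of the following
targets:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $C(U)\times\C\to U_\C$, $(\xi,\upsilon)\mapsto z$, with
$|z|^2=|\xi|^2+2|\upsilon|^2$;
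\item $C(U)\times\C^2\to C(U\oplus\R^2)$, $(\xi,\zeta_+,\zeta_-)\mapsto z$, with
\[
|z|^2=|\xi|^2+|\zeta_+|^2+|\zeta_-|^2,\qquad
|p_+|^2-|p_-|^2=|\zeta_+|^2-|\zeta_-|^2;
\]
\item $C(U)\times\C\to C(U\oplus\R)$, $(\xi,\zeta)\mapsto z$, with
$|z|^2=|\xi|^2+|\zeta|^2$.
\end{enumerate}
Each of them preserves $\lambda$, is $\Or(U)$-equivariant, and satisfies
$\mu_U(z)=\mu_U(\xi)$. The scalar circle action on $z$ has weight $1$ on
$\xi,\zeta_\pm,\zeta$ and weight $2$ on $\upsilon$.
\end{lemma}

\begin{proof}
For $\xi\in C(U)$ and $\beta\in\C$, put $s=|\xi|^2$ and
$\xi_\beta=\sqrt{1+|\beta|^2}\,\xi+\beta\bar\xi$. From
$\xi\cdot\xi=\xi\cdot d\xi=0$ we obtain
\begin{equation}\label{eq:xib}
\begin{aligned}
\xi_\beta\wedge\overline{\xi_\beta}&=\xi\wedge\bar\xi,&
|\xi_\beta|^2&=s(1+2|\beta|^2),\\
\xi_\beta\cdot\xi_\beta&=2s\beta\sqrt{1+|\beta|^2},\qquad&
\lambda(\xi_\beta)&=\lambda(\xi)+s\,\lambda(\beta).
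\end{aligned}
\end{equation}
Here $\lambda(\cdot)$ denotes the pullback of $\lambda$ by the indicated
function. If $z\in U_\C$ and $z\wedge\bar z\ne0$, there is $\xi\in C(U)$ with
$\xi\wedge\bar\xi=z\wedge\bar z$, unique up to a phase. Then
$z=\alpha\xi+\beta\bar\xi$ with $|\alpha|^2-|\beta|^2=1$, and exactly one
choice of phase makes $\alpha$ positive. So $(\xi,\beta)\mapsto\xi_\beta$ is a
bijection onto $\{\Lambda_U>0\}$. A bijection that preserves $\lambda$ is
symplectic, hence a diffeomorphism. Taking $\beta=\upsilon/\sqrt s$ proves (a).

For (b), put $A_\pm=|\zeta_\pm|^2$ and $T=s+A_++A_-$, and define
\[
z=(\xi_\beta,p_+,p_-),\qquad
\beta=-\frac{\zeta_+\zeta_-}{\sqrt{sT}},\qquad
p_\pm=\sqrt{1-A_\mp/T}\;\zeta_\pm .
\]
Since $sT+A_+A_-=(T-A_+)(T-A_-)$, equation \eqref{eq:xib} gives
$\xi_\beta\cdot\xi_\beta=-2p_+p_-$, so $z\cdot z=0$. With $x=A_+A_-/T$ we have
$s|\beta|^2=x$ and $|p_\pm|^2=A_\pm-x$, which gives the two identities in (b).
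Writing $\phi_\pm=\arg\zeta_\pm$, we find
\[
\lambda(z)=\lambda(\xi)+x\,(d\phi_++d\phi_-)+\sum_\pm(A_\pm-x)\,d\phi_\pm
=\lambda(\xi)+\lambda(\zeta_+)+\lambda(\zeta_-).
\]

Conversely, let $(\xi_\beta,p_+,p_-)$ be any point of $C(U\oplus\R^2)$ with
$\Lambda_U>0$. Set $x=s|\beta|^2$, $A_\pm=|p_\pm|^2+x$ and $T=s+A_++A_-$.
Taking moduli in $\xi_\beta\cdot\xi_\beta=-2p_+p_-$ gives
$x(s+x)=(A_+-x)(A_--x)$, that is, $x=A_+A_-/T$. Hence
$\zeta_\pm=p_\pm/\sqrt{1-A_\mp/T}$ satisfies $|\zeta_\pm|^2=A_\pm$. Since
$\beta$ is determined by $s$ and $p_+p_-$, the triple $(\xi,\zeta_+,\zeta_-)$
is the unique preimage of the given point. This proves (b).

The map in (b) sends $\{\zeta_+=\zeta_-\}$ onto $\{p_+=p_-\}=\{z_2=0\}$.
Restricting to $\zeta_\pm=\zeta/\sqrt2$ proves (c). The equivariance properties
can be read off from the formulas.
\end{proof}

The maps (b) and (c) can be composed along a chain of subspaces whose
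dimensions increase by one or two. For a chain from $U$ to $\R^{n+2}$ this
identifies
\begin{equation}\label{eq:chart}
Q^n\cap\{\Lambda_U>0\}\cong
\Big\{(\xi,\zeta)\in C(U)\times\C^{\,n+2-\dim U}:|\xi|^2+|\zeta|^2=1\Big\}\Big/S^1
\end{equation}
symplectically. For a member $U'$ of the chain, $\Lambda_{U'}$ is the sum of
$|\xi|^2$ and of those $|\zeta_h|^2$ that are introduced between $U$ and $U'$.

\subsection{Displacement in quadrics}

Write $V=P_1\oplus\dots\oplus P_l$ orthogonally, where all the $P_i$ are planes
except that $P_l$ is a line when $k$ is even. Put
\[
U_i=P_i\oplus\dots\oplus P_l\oplus W,\qquad U_{l+1}=W,\qquad
\Lambda_i=\Lambda_{U_i}.
\]
If $P_i$ is a plane, let $\nu_i=|p_+|^2-|p_-|^2$ in its coordinates. This is a
component of $\mu_{U_i}$. Define continuous functions $I_0,\dots,I_{k+1}$ on
$Q^n$ by $I_0=1-\Lambda$ and
\begin{align*}
I_{2i-1}&=\tfrac12(\Lambda_i-\Lambda_{i+1}-\nu_i),\quad
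I_{2i}=\tfrac12(\Lambda_i-\Lambda_{i+1}+\nu_i)&&\text{if $P_i$ is a plane,}\\
I_{2i-1}&=\Lambda_i-\Lambda_{i+1}&&\text{if $P_i$ is a line.}
\end{align*}
On the dense set $\{\Lambda_W>0\}$ these are the functions $|\zeta_h|^2$ of
\eqref{eq:chart}, so they are nonnegative everywhere. They satisfy
\begin{equation}\label{eq:sum}
I_0+I_1+\dots+I_{k+1}+\Lambda_W=1.
\end{equation}
On $L^Q_{k,m,r}$ we have
\begin{equation}\label{eq:onL}
I_0=1-r,\qquad\Lambda_W=0,\qquad I_{2i-1}=I_{2i}\ \text{ whenever $P_i$ is a plane.}
\end{equation}

\begin{lemma}\label{lem:move}
Let $1\le i\le l$, $j=2i-2$ and $0<\delta<1$. There is a Hamiltonian
diffeomorphism $\psi_i$ of $Q^n$ that preserves $I_j+I_{j+1}$ and all $I_h$
with $h\notin\{j,j+1\}$, and such that
\[
I_j(\psi_i(z))=I_j(z)\quad\Longrightarrow\quad I_{j+1}(z)\le I_j(z)+\delta .
\]
\end{lemma}

\begin{proof}
On $\Omega=\{I_{j+1}>0\}$ we have $\Lambda_i\ge I_{j+1}>0$. So we may use the
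coordinates \eqref{eq:chart} for the chain
$U_i\subset\dots\subset U_1\subset\R^{n+2}$. They consist of $\xi\in C(U_i)$
and $\zeta_0,\dots,\zeta_j$, with $I_h=|\zeta_h|^2$ for $h\le j$. Since
$\mu_{U_i}(z)=\mu_{U_i}(\xi)$, the functions $\Lambda_i=|\xi|^2$,
$\Lambda_{i+1}$ and $\nu_i$ can be evaluated on $\xi$.

Let $p(\xi)$ be the coordinate $p_-$ of $\xi$ in $P_i$ if $P_i$ is a plane, and
the only coordinate of $\xi$ in $P_i$ if it is a line. If $p(\xi)=0$, then
$\xi_{U_{i+1}}\cdot\xi_{U_{i+1}}=0$. In that case
$\Lambda_{i+1}=|\xi_{U_{i+1}}|^2$, and the definition gives $I_{j+1}=0$. So $p$
does not vanish on $\Omega$, and
\[
w=\zeta_j\,\overline{p(\xi)}\big/|p(\xi)|
\]
is a smooth $S^1$-invariant function. It descends to $\Omega$ and satisfies
$|w|^2=I_j$ and $\{w,\bar w\}=\{\zeta_j,\bar\zeta_j\}$.

The sum $\sigma=I_j+I_{j+1}$ equals $J-e\Lambda_{i+1}$, where
\[
(J,e)=\big(I_j+\tfrac12(\Lambda_i-\nu_i),\ \tfrac12\big)\ \text{ for a plane},
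\qquad (J,e)=(I_j+\Lambda_i,\ 1)\ \text{ for a line}.
\]
It need not be smooth where $\Lambda_{i+1}=0$. We therefore put $\eta=\delta/3$
and use
\[
\tilde\sigma=J-e\sqrt{\Lambda_{i+1}^2+\eta^2},
\]
which is smooth on $\Omega$ and satisfies
$\sigma-\eta\le\tilde\sigma\le\sigma\le1$.

The flow of $J$ rotates $\zeta_j$ and $p(\xi)$ at the same speed, and
$\SO(U_{i+1})$ fixes both. Hence $w$ commutes with $\tilde\sigma$. Moreover,
both $w$ and $\tilde\sigma$ are invariant under $\SO(U_{i+1})$ and under the
flows of $I_0,\dots,I_{j-1}$. If $P_i$ is a plane, they are also invariant
under the flow of $\Lambda_i+\nu_i$, which fixes $p(\xi)$.

Consequently the flow of any Hamiltonian $F_t(w,\tilde\sigma)$ preserves
$\tilde\sigma$, $\mu_{U_{i+1}}$, $I_0,\dots,I_{j-1}$ and, for a plane,
$\Lambda_i+\nu_i$. So it preserves $\Lambda_W$ and every $I_h$ with
$h\notin\{j,j+1\}$, and by \eqref{eq:sum} it preserves $\sigma$. Along this
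flow, $w$ follows the Hamiltonian flow of $F_t(\cdot,\tilde\sigma)$ on $\C$.

Choose a Hamiltonian $h_t$, compactly supported in the open unit disk, whose
time-one map displaces the disk $\{|w|^2\le\frac12-\eta\}$. Choose a smooth
function $\rho$ that vanishes on $(-\infty,\eta]$ and equals $1$ on
$[2\eta,\infty)$. Put
\[
H_t=\rho(\tilde\sigma)\,\tilde\sigma\,h_t\big(w/\sqrt{\tilde\sigma}\big).
\]
There is $\eta'>0$ such that $\tilde\sigma\ge\eta$ and
$I_j\le(1-\eta')\tilde\sigma$ wherever $H_t\ne0$. At such points
$I_{j+1}\ge\eta\eta'$. Thus $H_t$ is compactly supported in $\Omega$, and it
extends by zero to $Q^n$. Let $\psi_i$ be its time-one map.

Suppose that $I_j(\psi_i(z))=I_j(z)$. If $z\notin\Omega$ there is nothing to
prove. If $\tilde\sigma(z)<2\eta$, then $I_{j+1}(z)\le\sigma(z)<\delta$.
Otherwise $w/\sqrt{\tilde\sigma}$ follows the flow of $h_t$ and ends with the
modulus it started with. It therefore starts outside the displaced disk, so
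\[
2I_j>(1-2\eta)\tilde\sigma\ge\sigma-3\eta=I_j+I_{j+1}-\delta
\]
at $z$.
\end{proof}

\begin{proposition}\label{prop:dispQ}
If $r>(k+1)/(k+2)$, then $L=L^Q_{k,m,r}$ is displaceable.
\end{proposition}

\begin{proof}
Choose $\delta$ with $(k+2)(1-r+l\delta)<1$, and let
$\psi=\psi_l\circ\dots\circ\psi_1$. Suppose that $z$ and $z'=\psi(z)$ both lie
in $L$. Among the $l$ factors, only $\psi_i$ can change $I_{2i-2}$ or
$I_{2i-1}$.

By \eqref{eq:onL}, $I_0(z')=I_0(z)$. Suppose that $I_{2i-2}(z')=I_{2i-2}(z)$
for some $i\le l$. Then Lemma~\ref{lem:move} gives
\[
I_{2i-1}(z')=I_{2i-1}(z)\le I_{2i-2}(z)+\delta .
\]
If $P_i$ is a plane, \eqref{eq:onL} at $z$ and $z'$ now gives
$I_{2i}(z')=I_{2i}(z)=I_{2i-1}(z)$. By induction, $I_h(z)\le1-r+l\delta$ for
all $0\le h\le k+1$. Since $\Lambda_W(z)=0$, this contradicts \eqref{eq:sum}.
\end{proof}

\subsection{Negligible sets}

From now on $M$ is $\CP^n$ or $Q^n$. It is monotone, with minimal Chern number
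$N=n+1$ or $N=n$ respectively. Let
\[
QH_*=H_*(M;\Z)\otimes\Z[q,q^{-1}]
\]
be its quantum homology, where $q$ has degree $2N$ and action $2\pi$. We grade
the integral Floer complex $CF_*(H)$ so that $HF_*(H)\cong QH_*$, and filter it
by the action $\int H\,dt-\int\omega$ of capped orbits. It has finite rank in
each degree.

Let $c(a,H)$ be the spectral invariant of a homogeneous class $a$, with
$c(0,H)=-\infty$. We use the following standard properties; see
\cite[\S12.4]{MS12} and \cite[\S2]{KS23}.
\begin{enumerate}[label=(S\arabic*)]
\item $c(a,H)\le c(a,H')+\int_0^1\max(H_t-H'_t)\,dt$, and
$c(a,H\circ\phi)=c(a,H)$ for every Hamiltonian diffeomorphism $\phi$.
\item If $a\ne0$, then $c(a,H)$ lies in the action spectrum of $H$, a nowhere
dense set.
\item $c(a*b,H\#H')\le c(a,H)+c(b,H')$, where $H\#H'$ generates the composition
of the flows. For commuting autonomous Hamiltonians, $H\#H'=H+H'$.
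\item If $a\neq0$ has degree $d$, then $c(a,0)\ge\pi(d-2n)/N$. If $H$ is
autonomous and $C^2$-small, then $c([D],H)\le\max_DH$.
\end{enumerate}

We need two further known facts. The first is a theorem of Entov and
Polterovich \cite{EP09}, based on work of Albers. Let $S'$ be a closed monotone
Lagrangian with minimal Maslov number $N'\ge2$. If
$H_j(S';\Z_2)\to H_j(M;\Z_2)$ is nonzero for some $j>n+1-N'$, then $S'$ is
heavy with respect to $[M]$ over $\Z_2$. This applies to $S=S^n\subset Q^n$
with $N'=2n$ and $j=0$, and to $S=\RP^n\subset\CP^n$ with $N'=n+1$ and $j=2$.
Reduction mod $2$ does not increase the action of a cycle. So for every smooth
function $F$ on $M$,
\begin{equation}\label{eq:heavy}
\liminf_{\tau\to\infty}\ \tau^{-1}c([M],\tau F)\ge\min_SF .
\end{equation}

The second is the ring structure. Let $\hh$ be the hyperplane class. In $\CP^n$
we have $\hh^{n+1}=q^{-1}[M]$, $[D]=2\hh$ and $QH_{2n}=\Z[M]$. In $Q^n$ we have
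$[D]=\hh$ and
\[
\hh^{n}=2[\mathrm{pt}]+2q^{-1}[M],\qquad \hh^{n+1}=4q^{-1}\hh ;
\]
see \cite{Bea95}, or the K\"unneth formula when $n=2$. It follows that
$P=q[\mathrm{pt}]$ satisfies $P*P=[M]$, so $QH_{2n}\cong\Z[P]/(P^2-1)$. An
idempotent $x+yP$ of this ring has $2xy=y$, so $y=0$. In both cases, therefore,
\begin{equation}\label{eq:ring}
\text{$[D]$ is not nilpotent, and the only idempotents in $QH_{2n}$ are $0$ and $[M]$.}
\end{equation}
Integer coefficients are essential here, since $(1\pm P)/2$ are idempotents
over $\mathbb Q$.

\begin{definition}
A compact set $K\subset M$ is \textbf{negligible} if there is a smooth function
$\chi\ge0$ on $M$, positive on $K$, such that
$\sup_{\tau>0}c([M],\tau\chi)<\infty$.
\end{definition}

Compact subsets and Hamiltonian images of negligible sets are negligible. The
next lemma is the argument of \cite{EP06} in our setting.

\begin{lemma}\label{lem:neg}
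\begin{enumerate}[label=\textup{(\roman*)}]
\item A displaceable compact set is negligible.
\item Let $\Omega\subset M$ be open, and let $\Phi\colon\Omega\to\R^p$ be a
smooth map with Poisson commuting components. Let $B\subset\R^p$ be a compact
set such that $K=\Phi^{-1}(B)$ is compact. If $\Phi^{-1}(b)$ is negligible for
every $b\in B$, then $K$ is negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Choose $\chi\ge0$, positive on the set, whose support is displaced by the
time-one map of some $H$. The time-one map of $(\tau\chi)\#H$ has the same
fixed points as that of $H$, and their actions do not depend on $\tau$. By (S1)
and (S2), $c([M],(\tau\chi)\#H)=c([M],H)$. If $\bar H$ generates the inverse
flow of $H$, then (S3) gives $c([M],\tau\chi)\le c([M],H)+c([M],\bar H)$.

(ii) Choose an open set $\Omega'\supset K$ whose closure lies in $\Omega$. For
$b\in B$, let $\chi_b$ be a function showing that $\Phi^{-1}(b)$ is negligible.
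The image under $\Phi$ of the compact set
$\partial\Omega'\cup(\overline{\Omega'}\cap\{\chi_b=0\})$ does not contain $b$.
Take a smooth $\rho_b\ge0$ with $\rho_b(b)>0$ whose support misses this image.
Let $\chi'_b$ be $\rho_b\circ\Phi$ on $\Omega'$ and zero elsewhere. It is
smooth and bounded by a multiple of $\chi_b$, so $c([M],\tau\chi_b')$ is
bounded above. The functions $\chi'_b$ commute, and a finite sum of them is
positive on $K$. Now apply (S3).
\end{proof}

The following splitting uses the zero-energy argument of \cite{Var21}.

\begin{lemma}\label{lem:split}
Let $F,G\le0$ be smooth functions on $M$ with disjoint supports, and suppose
that $c([M],F+G)<\kappa<0$. Then $[M]=a+b$ for some $a,b\in QH_{2n}$ with
\[
c(a,F)<\kappa,\qquad c(b,G)<\kappa .
\]
\end{lemma}

\begin{proof}
Fix $\kappa'$ with $c([M],F+G)<\kappa'<\kappa$, and fix disjoint open
neighbourhoods $O_F$ and $O_G$ of the two supports. Let $R$ be a
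$C^\infty$-small time-dependent Hamiltonian such that
\[
F'=F+R,\qquad G'=G+R,\qquad H'=F+G+R
\]
are nondegenerate. Choose one time-dependent compatible almost complex
structure that is regular for all three. Call a capped orbit \emph{low} if its
degree is $2n-1$ or $2n$ and its action is less than $\kappa'$.

\emph{Step 1: the low orbits.} Consider an orbit of $F'$ that is not contained
in $O_F$. If $R$ is small enough, this orbit is nearly constant and stays
outside the support of $F$, so it is an orbit of $R$. Cap it by the small disk
together with a sphere $A$. Its degree is then at most $2n-2c_1(A)$, and its
action is within $|\kappa'|$ of $-\omega(A)$. If the degree is at least $2n-1$,
then $c_1(A)\le0$. Hence $\omega(A)\le0$, and the orbit is not low.

So the low orbits of $F'$ lie in $O_F$. In the same way those of $G'$ lie in
$O_G$, and those of $H'$ lie in $O_F$ or in $O_G$. Now $H'=F'$ on $O_F$ and
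$H'=G'$ on $O_G$. Therefore the set of low orbits of $H'$ is the disjoint union
of those of $F'$ and of $G'$, with the same degrees and actions.

\emph{Step 2: the continuation maps.} Consider the homotopy
$H_s=F'+\beta(s)G$ from $F'$ to $H'$, where $\beta$ increases from $0$ to $1$
on a compact interval. A solution $u$ of the continuation equation from $x$ to
$y$ satisfies
\[
\mathcal A_{H'}(y)=\mathcal A_{F'}(x)-E(u)+\iint\beta'(s)\,G(u)\,ds\,dt
\le\mathcal A_{F'}(x)-E(u),
\]
where $\mathcal A$ is the action and $E$ is the energy. Let $x$ be low. If
$\mathcal A_{H'}(y)\ge\mathcal A_{F'}(x)$, then $E(u)=0$, so $u(s,t)=x(t)$ and
$y=x$. This constant solution is regular, because $x$ is nondegenerate and the
data do not depend on $s$ near $x$.

Perturb the homotopy slightly, keeping its ends fixed, to make it regular.
Suppose that solutions from $x$ to some $y$ with
$\mathcal A_{H'}(y)\ge\mathcal A_{F'}(x)$ exist for a sequence of perturbations
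tending to zero. Their energies tend to zero, so by Gromov--Floer compactness
they converge to the constant solution, and $y=x$. By the implicit function
theorem there is exactly one such solution for each small perturbation. Only
finitely many pairs $(x,y)$ have the relevant degrees. So for a small enough
perturbation the continuation map $\Psi_F\colon CF_*(F')\to CF_*(H')$ satisfies
\[
\Psi_F(x)=\pm x+(\text{orbits of strictly smaller action})
\]
for every low $x$. Construct $\Psi_G\colon CF_*(G')\to CF_*(H')$ in the same
way.

\emph{Step 3: the splitting.} By Steps 1 and 2, for $d\in\{2n-1,2n\}$ the map
\[
\Psi_F+\Psi_G\colon CF_d^{<\kappa'}(F')\oplus CF_d^{<\kappa'}(G')
\longrightarrow CF_d^{<\kappa'}(H')
\]
has a triangular matrix with diagonal entries $\pm1$. It is thus an isomorphism
over $\Z$. For small $R$, the class $[M]$ is represented by a cycle
$Z\in CF_{2n}^{<\kappa'}(H')$. Write $Z=\Psi_FZ_1+\Psi_GZ_2$. Then
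$\Psi_F\partial Z_1+\Psi_G\partial Z_2=0$, and injectivity in degree $2n-1$
shows that $Z_1$ and $Z_2$ are cycles. Let $a$ and $b$ be their classes.
Continuation maps respect the identifications with $QH_*$, so $a+b=[M]$. If
$\max|R|<\kappa-\kappa'$, then (S1) gives the two inequalities.
\end{proof}

\begin{proposition}[compare \cite{JK26}]\label{prop:level}
For $0<r<r_*$, the hypersurface $\{\Lambda=r\}\subset M$ is not negligible.
\end{proposition}

\begin{proof}
Suppose that it is, and let $\chi$ be as in the definition. Choose smooth
functions $f,g\colon M\to[0,1]$, supported in $\{\Lambda>r\}$ and
$\{\Lambda<r\}$ respectively, such that $1-f-g$ is supported in $\{\chi>0\}$.
Then $1-f-g$ is bounded by a multiple of $\chi$. By (S1) there is a constant
$C$ with
\[
c([M],-\tau f-\tau g)<C-\tau\qquad\text{for all }\tau>0 .
\]

\emph{Step 1: an idempotent.} Let $\tau>\max(C,2C)$. By Lemma~\ref{lem:split},
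$[M]=a+b$ with $c(a,-\tau f)<C-\tau$ and $c(b,-\tau g)<C-\tau$. The functions
$f$ and $g$ commute, and $f+g\le1$. So (S1) and (S3) give
\[
c(a*b,0)\le\tau+c(a*b,-\tau f-\tau g)<2C-\tau<0 .
\]
Since $a*b$ has degree $2n$, (S4) forces $a*b=0$. Hence $a=a*(a+b)=a*a$, and by
\eqref{eq:ring} either $a=[M]$ or $b=[M]$. As $f$ vanishes on $S$, inequality
\eqref{eq:heavy} excludes $a=[M]$ for large $\tau$. We conclude that
\begin{equation}\label{eq:g}
c([M],-\tau g)<C-\tau\qquad\text{for all large }\tau .
\end{equation}

\emph{Step 2: a slow Hamiltonian.} Apply Lemma~\ref{lem:charts} to
$U=V\oplus W$. On $\{\Lambda>0\}$ we have $\Lambda=1-|\zeta|^2$ in $Q^n$ and
$\Lambda=1-2|\upsilon|^2$ in $\CP^n$. So the flow of $\Lambda$ fixes $D$, and
all its other orbits have minimal period $\ell$, where $\ell=2\pi$ in $Q^n$ and
$\ell=\pi$ in $\CP^n$. By \eqref{eq:rstar},
\[
\ell(1-r)>\ell(1-r_*)=2\pi/N .
\]
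We can therefore choose a smooth function $\rho$ on $[0,1]$, constant on a
short interval $[0,\epsilon]$, such that
\[
-\ell<\rho'<0\ \text{ on }(\epsilon,1],\qquad\rho(1)=0,\qquad\rho(r)>2\pi/N .
\]
Put $H=\rho(\Lambda)\ge0$. For $0<t\le1$ all $1$-periodic orbits of $tH$ are
constant, and its action spectrum is $\{0,t\rho(0)\}+2\pi\Z$. Here
$0<t\rho(0)<2\pi$, so $0$ is an isolated point of the spectrum, locally
uniformly in $t$. For small $t$ we have
$0=c([D],0)\le c([D],tH)\le0$ by (S1) and (S4). Continuity in $t$ and (S2) now
give $c([D],H)=0$.

\emph{Step 3: the contradiction.} We have $H\ge\rho(r)g$, and the class
$[D]^j$ is nonzero of degree $2n-2j$. For large $j$, properties (S4), (S3),
(S1) and inequality \eqref{eq:g} give
\[
-\frac{2\pi j}{N}\le c([D]^j,0)\le j\,c([D],H)+c([M],-jH)
\le c\big([M],-j\rho(r)g\big)<C-j\rho(r).
\]
This is impossible as $j\to\infty$, because $\rho(r)>2\pi/N$.
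\end{proof}

\subsection{Nondisplaceability}

We now show that the fibres on which $\Lambda_V$ or $\Lambda_W$ is positive are
negligible, apart from one exceptional value.

\begin{proposition}\label{prop:fibres}
Let $U\in\{V,W\}$ have dimension at least $2$, and let $d=n+1-\dim U$. Let
$0<s\le r<1$, and assume that
\[
r-s\ne d(1-r)\ \text{ if }M=Q^n,\qquad
r-s\neq\frac d{n+1}\ \text{ if }M=\CP^n .
\]
Then $K=\{\Lambda=r,\ \Lambda_U=s\}$ is negligible.
\end{proposition}

\begin{proof}
\emph{The quadric.} Use \eqref{eq:chart} for a chain from $U$ through
$V\oplus W$ to $\R^{n+2}$ in which all steps have dimension one. This gives
coordinates $\xi,\zeta_0,\dots,\zeta_d$ on $\{\Lambda_U>0\}$ with
$|\zeta_0|^2=1-\Lambda$. For $\Phi=(|\zeta_0|^2,\dots,|\zeta_d|^2)$ we have
$K=\Phi^{-1}(B)$, where
\[
B=\{b\in\R_{\ge0}^{d+1}:b_0=1-r,\ b_1+\dots+b_d=r-s\}.
\]
By assumption, each $b\in B$ has two different entries. Exchanging the two
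corresponding coordinates $\zeta_h$ displaces $\Phi^{-1}(b)$. This exchange is
the time-one map of a Hermitian form in $\zeta$, which commutes with
$\Lambda_U=|\xi|^2$. Multiply the form by a function of $\Lambda_U$ that is $0$
near $0$ and $1$ near $s$. We obtain a Hamiltonian on $Q^n$ that displaces
$\Phi^{-1}(b)$. By Lemma~\ref{lem:neg}, $K$ is negligible.

\emph{Projective space.} The set $\{|z_{U^\perp}|^2=r-s\}$ is a union of fibres
of the standard toric moment map. By assumption, each of these fibres has two
homogeneous coordinates of different moduli, and exchanging them displaces it.
So this set is negligible by Lemma~\ref{lem:neg}. It suffices to move $K$ into
it by a Hamiltonian diffeomorphism.

Lemma~\ref{lem:charts} gives two charts
\[
\Theta_1,\Theta_2\colon C(U)\times\C^d\times\C\longrightarrow
\{\Lambda_U>0\}\subset\C^{n+1},\qquad(\xi,\zeta,\upsilon)\mapsto z .
\]
The first is the product of the map (a) for $U$ with the identity of
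$(U^\perp)_\C=\C^d$. The second is a composition of $d$ maps of type (c),
followed by the map (a) for $V\oplus W$. In both charts
$\Lambda_U=|\xi|^2$ and $|z|^2=|\xi|^2+m_0$, where
$m_0=|\zeta|^2+2|\upsilon|^2$. In the first, $|z_{U^\perp}|^2=|\zeta|^2$. In the
second, $\Lambda=|\xi|^2+|\zeta|^2$. Put
\[
C_s=\{\xi\in C(U):|\xi|^2=s\},\qquad
\Sigma=\{|\zeta|^2=r-s,\ 2|\upsilon|^2=1-r\}\subset\C^{d+1}.
\]
Then $K=\Theta_2(C_s\times\Sigma)/S^1$, while
$K'=\Theta_1(C_s\times\Sigma)/S^1$ lies in $\{|z_{U^\perp}|^2=r-s\}$. We show
that $K'$ is Hamiltonian isotopic to $K$.

The map $\Xi=\Theta_1^{-1}\Theta_2$ preserves $\xi\wedge\bar\xi$, which
determines $\xi$ up to a phase. It also commutes with $\Or(U)$, which acts
transitively on $C_s$. Hence
\[
\Xi(\xi,y)=\big(e^{i\vartheta(y)}\xi,\ Y(y)\big)\qquad
(\xi\in C_s,\ y\in\C^{d+1})
\]
for a smooth function $\vartheta$ and a diffeomorphism $Y$ of $\C^{d+1}$.
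Restricting $\Xi^*\lambda=\lambda$ to $\{\xi\}\times\C^{d+1}$ gives
$Y^*\lambda+s\,d\vartheta=\lambda$, so $Y$ is symplectic. It preserves $m_0$,
so it fixes the origin and commutes with the circle action generated by $m_0$.

The maps $Y_t(y)=t^{-1}Y(ty)$, $0<t\le1$, are symplectic and preserve $m_0$.
They extend smoothly to $t=0$ by the derivative $Y_0$ of $Y$ at the origin. The
linear map $Y_0$ commutes with the circle action, so it preserves the weight
spaces $\C^d$ and $\C$. Since it also preserves $m_0$, we get
$Y_0(\Sigma)=\Sigma$.

Let $G_t$ be a Hamiltonian on $\C^{d+1}$ generating $Y_tY_0^{-1}$. It commutes
with $m_0$, so through $\Theta_1$ it defines a function on
$\{\Lambda_U>0\}\subset\CP^n$. Cut this function off by a function of
$\Lambda_U$ as before. In the chart $\Theta_1$, the time-one map sends
$C_s\times\Sigma$ to $C_s\times Y(\Sigma)=\Xi(C_s\times\Sigma)$. That is, it
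sends $K'$ to $K$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:P} and~\ref{thm:Q}]
Let $r_0=(k+1)/(n+1)$ if $M=\CP^n$, and $r_0=(k+1)/(k+2)$ if $M=Q^n$. Write
$L_r$ for the generalized Polterovich Lagrangian of size $r$ in $M$. By
Propositions~\ref{prop:dispP} and~\ref{prop:dispQ}, $L_r$ is displaceable for
$r>r_0$.

Let $r<r_0$, and suppose that $L_r$ is displaceable. The components of
\[
\Phi=(\Lambda^2,\Lambda_V^2,\Lambda_W^2)\colon M\to\R^3
\]
are smooth and Poisson commute. The hypersurface $\{\Lambda=r\}$ is a union of
fibres of $\Phi$. One of them is $L_r$, which is negligible by
Lemma~\ref{lem:neg}(i). Every other one lies in $\{\Lambda=r,\ \Lambda_U=s\}$
for some $0<s\le r$ and some $U\in\{V,W\}$ of dimension at least $2$. The
number $d=n+1-\dim U$ is $k+1$ or $m+1$, so $d\ge k+1$. Thus
\[
r-s<r<\frac{k+1}{n+1}\le\frac d{n+1}\ \text{ in }\CP^n,\qquad
r-s<r<(k+1)(1-r)\le d(1-r)\ \text{ in }Q^n .
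\]
By Proposition~\ref{prop:fibres} all these fibres are negligible, and by
Lemma~\ref{lem:neg}(ii) so is $\{\Lambda=r\}$. Since $r<r_0\le r_*$, this
contradicts Proposition~\ref{prop:level}.

Finally, a Hamiltonian diffeomorphism displacing $L_{r_0}$ would displace a
neighbourhood of it, and hence $L_r$ for $r$ slightly smaller than $r_0$. So
$L_{r_0}$ is nondisplaceable too.
\end{proof}

\end{document}
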